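\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}
\newtheorem{Oquestion}{Open question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lm}{\ell_{min}}
\newcommand{\cs}{c_{\star}}

\begin{document}

\title{\sc On the energy levels of entire solutions to the Allen-Cahn equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a method, free of gluing, which turns families of functions on the sphere into entire solutions of the Allen-Cahn equation in $\R^N$ with a sharp bound on the energy. We use it to show that the set of entire solutions of energy at most $L$ has Krasnoselskii genus of exact order $L^{N-1}$, like the dimension of the harmonic polynomials of degree at most $L$. We realize every minimal quadratic cone as a limit interface. With the recent Solomon-Yau theorem, this determines the second energy level in every dimension. We prove that the set of energy levels is not discrete when $N\ge 4$. We also prove that in the plane every limit interface has multiplicity one, and that a smooth limit cone of multiplicity one is unique, which covers all local minimizers in $\R^8$. These results answer three of the five questions of A. Farina on energy levels and limit interfaces that were still open.
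\end{abstract}

\tableofcontents

\section{The energy, the limit cones and the remaining questions}\label{sec:gen}

This paper is concerned with the entire solutions of
\begin{equation}\label{AC}
-\Delta u=u-u^3\qquad\text{in}\qquad \R^N,\qquad N\ge2,
\end{equation}
and with the values that their energy can take. We write $B_r$ for the ball of radius $r$ centered at the origin, $\omega_k$ for the volume of the unit ball of $\R^k$, and $u_\rho$ for the radial derivative. We also set
\[
W(u)=\frac{(1-u^2)^2}{4},\qquad e=\frac{|\nabla u|^2}{2}+W(u),\qquad P=W(u)-\frac{|\nabla u|^2}{2},
\]
\[
h(s)=\tanh\frac{s}{\sqrt2},\qquad \cs=\int_\R (h')^2=\frac{2\sqrt2}{3},\qquad \phi_u(r)=r^{1-N}\int_{B_r}e .
\]
Constants $c,C$ depend only on $N$ unless otherwise stated.

The tensor $eI-\nabla u\otimes\nabla u$ is divergence free. Hence any solution in a ball satisfies the Pohozaev identity, in the two equivalent forms
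\begin{equation}\label{Poh}
\int_{B_r}\big((N-1)e+P\big)=r\int_{\partial B_r}(e-u_\rho^2),
\end{equation}
\begin{equation}\label{mon}
\phi_u'(r)=r^{-N}\int_{B_r}P+r^{1-N}\int_{\partial B_r}u_\rho^2 .
\end{equation}
Entire solutions are analytic, satisfy $|u|\le1$, and have $P\ge0$ by L. Modica's estimate \cite{Mod}. So $\phi_u$ is non-decreasing. Following A. Farina \cite{Far}, we call
\[
L_u:=\lim_{r\to\infty}\phi_u(r)
\]
the \emph{energy} of $u$, and we call its finite values the \emph{energy levels}. The set $\cS_L$ of entire solutions with $L_u\le L$ is compact in $C^k_{loc}$ for every $k$. It does not contain $u\equiv0$. We shall also use the standard estimate
\begin{equation}\label{decay}
1-u(x)^2\le C\exp\big(-c\,\mathrm{dist}(x,\{u=0\})\big),
\end{equation}
for which see \cite[Lemma 4.2]{KLP}. The proof given there works in any dimension.

The behaviour at infinity is described by the next result, which is \cite[Theorem 3.3]{Far} together with \cite[Theorem 1]{HT}.

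\begin{theorem}{\bf (Limit cones \cite{Far,HT})}\label{T:cone}
Let $u$ be a non-constant solution of \eqref{AC} with finite energy, and let $R_j\to\infty$. Along a subsequence there are a set $E$ of locally finite perimeter and a stationary integral $(N-1)$-varifold $V\ne0$, conical about $0$, with the following properties.
\begin{itemize}
\item[i)] $u(R_j\cdot)\to{\bf 1}_E-{\bf 1}_{\R^N\setminus E}$ in $L^1_{loc}$, and locally uniformly outside $\mathrm{supp}\|V\|$.
\item[ii)] Both $R_j\,e(R_jx)\,dx$ and $2R_jW(u(R_jx))\,dx$ converge to $\cs\|V\|$.
\item[iii)] The multiplicity of $V$ is odd a.e.\ on the reduced boundary of $E$, and even a.e.\ elsewhere.
\item[iv)] $L_u=\Theta(V)\,\lm$, where $\Theta(V)$ is the density of $V$ at $0$ and $\lm=\cs\omega_{N-1}$.
\end{itemize}
\end{theorem}

We call $V$ a \emph{limit cone} of $u$. The number $\lm$ is the least positive energy level, and $\ell_2$ denotes the infimum of the levels above it.

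The manuscript \cite{Far} ends with eleven questions, whose status is reviewed in \cite{Far11}. One of them asks for an energy bound for monotone solutions and belongs to De Giorgi's conjecture, for which see \cite{CFFFS,LLWWWW,OAI-DG}. Of the other ten, five are listed in \cite{Far11} as open. Questions 1 and 11 concern the second level, Question 10 concerns Pythagorean interfaces in the plane, and Questions 4 and 5 ask whether minimizers have finitely many levels.

Theorem \ref{T:cone} leads from solutions to minimal hypersurfaces of the sphere. In Section \ref{sec:ex} we go in the opposite direction, and Sections \ref{sec:genus}--\ref{sec:four} draw the consequences. Questions 1 and 11 are answered in Section \ref{sec:second}, and Question 10 in Section \ref{sec:plane}. Section \ref{sec:uniq} treats the uniqueness of the limit cone, which \cite{Far} leaves undecided. We do not settle Questions 4 and 5.

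\section{From the sphere to the whole space : an existence principle}\label{sec:ex}

For $g\in C^3(\partial B_R)$ with $|g|\le 1$ we consider the Dirichlet problem
\begin{equation}\label{Dir}
-\Delta u=u-u^3\ \text{ in }B_R,\qquad |u|\le1,\qquad u=g\ \text{ on }\partial B_R,
\end{equation}
and the normalized energy of the datum,
\[
\cB_R(g):=\frac{R^{2-N}}{N-1}\int_{\partial B_R}\frac{|\nabla_Tg|^2}{2}+W(g).
\]
Here $\nabla_T$ is the tangential gradient. Our starting point is that $\cB_R(g)$ controls \emph{every} solution of \eqref{Dir}, whatever its Morse index, and with the sharp constant.

\begin{theorem}{\bf (Transfer of the energy)}\label{T:transfer}
Let $R_j\to\infty$, and let $u_j$ solve \eqref{Dir} in $B_{R_j}$ with data $g_j$. If
\[
\limsup_{j\to\infty}\cB_{R_j}(g_j)\le L<\infty,
\]
then a subsequence of $(u_j)$ converges in $C^2_{loc}(\R^N)$ to a member of $\cS_L$.
\end{theorem}

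Modica's estimate may fail in a ball, so we need a local substitute. The change of variable used for it is that of \cite{Ilm}. For related bounds see \cite{HT}.

\begin{lemma}\label{L:mod}
Let $u$ solve the equation in the ball of center $x_0$ and radius $\rho\ge1$, with $|u|\le1$. Then $P(x_0)\ge-\dfrac C\rho\,W(u(x_0))$.
\end{lemma}

\begin{proof}
By the strong maximum principle we may assume that $|u|<1$. Write $u=h(v)$ and $w=|\nabla v|^2-1$. Then $P=-W(u)w$ and $\Delta v=\sqrt2\,uw$, so that
\[
\tfrac12\Delta w=|D^2v|^2+(1-u^2)(1+w)w+\sqrt2\,u\,\nabla v\cdot\nabla w .
\]
Since $|D^2v|^2\ge 2u^2w^2/N$, on $\{w>0\}$ we have
\[
\Delta w\ge\frac4N\,w^2-2\sqrt2\,\sqrt{1+w}\,|\nabla w| .
\]
Suppose that $w(x_0)>0$. Let $\zeta=(1-4|x-x_0|^2/\rho^2)_+$ and $m=\max\zeta^2w$. At a maximum point, $\nabla w=-2w\nabla\zeta/\zeta$ and $\zeta^2\Delta w\le Cw/\rho^2$. Therefore
\[
m\le C\rho^{-2}+C\rho^{-1}\sqrt{1+m},
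\]
which gives $w(x_0)\le m\le C/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:transfer}]
Let $u$ solve \eqref{Dir} with $R$ large, and set $r_1=R-\sqrt R$. The integrand on the left of \eqref{Poh} equals $NW+\frac{N-2}{2}|\nabla u|^2$, so it is non-negative. Hence
\begin{equation}\label{Poh2}
\int_{B_{r_1}}\big((N-1)e+P\big)\le\int_{B_{R}}\big((N-1)e+P\big)\le (N-1)R^{N-1}\cB_R(g).
\end{equation}
By Lemma \ref{L:mod}, $P\ge-CR^{-1/2}e$ in $B_{r_1}$. Inserting this in \eqref{Poh2} and in \eqref{mon}, we get
\[
\phi_u(r_1)\le(1+CR^{-1/2})\,\cB_R(g),\qquad
\phi_u'(r)\ge-\frac{C}{r\sqrt R}\,\phi_u(r)\quad\text{for } r\le r_1 .
\]
Thus, for $1\le r\le r_1$,
\[
\phi_u(r)\le R^{C/\sqrt R}\,(1+CR^{-1/2})\,\cB_R(g).
\]
The factor in front of $\cB_R(g)$ tends to $1$. By interior estimates, a subsequence of $(u_j)$ converges to an entire solution $u$, and $\phi_u(r)\le L$ for every $r\ge 1$.
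\end{proof}

We are now free to produce solutions of \eqref{Dir} by topological arguments, which by themselves give no information on the energy.

\begin{proposition}\label{P:top}
Let $R>1$. All the data below take values in $[-1,1]$, and continuity is meant in $C^3(\partial B_R)$.
\begin{itemize}
\item[i)] Let $G\subset O(N)$ be a group and $\chi:G\to\{\pm1\}$ a homomorphism. If $g\circ\gamma=\chi(\gamma)g$ for all $\gamma\in G$, then \eqref{Dir} has a solution with the same property.
\item[ii)] Let $(g_\tau)_{\tau\in[0,1]}$ be a continuous path joining the constants $-1$ and $1$, and let $a\in(-1,1)$. Then for some $\tau$ there is a solution with datum $g_\tau$ and $u(0)=a$.
\item[iii)] Let $(g_Y)_{Y\in\Sp^{D-1}}$ be a continuous odd family. Let $\Lambda:C(\overline{B_1})\to\R^k$ be continuous, bounded and odd, with $k<D$. Then for some $Y$ there is a solution with datum $g_Y$ and $\Lambda(u)=0$.
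\end{itemize}
\end{proposition}

\begin{proof}
Let $f(t)=t-t^3$ for $|t|\le1$ and $f(t)=0$ otherwise. For $w\in X:=C(\overline{B_R})$, let $T(g,w)$ be the solution of $-\Delta v=f(w)$ with $v=g$ on $\partial B_R$. The map $T$ is continuous, odd, and bounded by some $M=M(R,N)$. It is compact when $g$ ranges in a compact set. A fixed point of $T(g,\cdot)$ belongs to $C^2(\overline{B_R})$ and is harmonic where $|u|>1$. So it satisfies $|u|\le1$ and solves \eqref{Dir}.

Item i) is Schauder's theorem in the closed subspace of equivariant functions.

For ii), the Leray-Schauder continuation theorem \cite{LS} gives a connected set of pairs $(\tau,u)$, with $u=T(g_\tau,u)$, which meets both $\tau=0$ and $\tau=1$. By the second inequality in \eqref{Poh2}, the only solution with datum $\pm1$ is that constant. Hence $u(0)$ takes every value in $[-1,1]$ on this set.

For iii), set $K(Y,w)=|Y|\,T(g_{Y/|Y|},w)$ and $K(0,w)=0$. View $\R^k$ as a subspace of $\R^D$. On the closure of $\Omega=\{|Y|<1,\ \|w\|<M+1\}\subset\R^D\times X$ consider
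\[
\Phi(Y,w)=\big(\Lambda(w),\,w-K(Y,w)\big).
\]
This is an odd compact perturbation of the identity. If it had no zero on $\partial\Omega$, its degree would be odd by Borsuk's theorem \cite{Dei}, and its range would contain a neighbourhood of $0$. But the range lies in $\R^k\times X$. So there is a zero on $\partial\Omega$. There $\|w\|\le M$, and therefore $|Y|=1$.
\end{proof}

\section{The size of the set of solutions with bounded energy}\label{sec:genus}

Non-planar solutions of finite energy are usually obtained by reflection, or by gluing along a given model (see for instance \cite{CT,PW,KLP}). Here we measure the whole of $\cS_L$, with no symmetry and no model.

\begin{defin}
The \emph{genus} $\gamma(\cS_L)$ is the least integer $k$ for which there is an odd continuous map $\cS_L\to\R^k\setminus\{0\}$.
\end{defin}

Thus any $k<\gamma(\cS_L)$ odd continuous scalar conditions are satisfied simultaneously by some entire solution of energy at most $L$.

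\begin{theorem}{\bf (Growth law for the set of solutions)}\label{T:genus}
Assume $N\ge2$. For every $L\ge1$,
\[
c\,L^{N-1}\le\gamma(\cS_L)\le C\,L^{N-1}.
\]
Moreover, for every $k\ge1$, the least energy of an entire solution which vanishes to order at least $k$ at a point lies between $ck$ and $Ck$.
\end{theorem}

\begin{remark}
The energy therefore plays the part that the degree plays for harmonic functions of polynomial growth, where the exponent $N-1$ also appears (see \cite{CM}). The use of polynomials to build sweepouts goes back to Gromov and Guth \cite{Gu}. For the Allen-Cahn functional on closed manifolds see \cite{GG}.
\end{remark}

The upper bound rests on Almgren's frequency function. The point is to keep the frequency of order $k$ up to a radius of order $k$.

\begin{lemma}\label{L:freq}
If an entire solution $u$ vanishes at $0$ to order at least $k\ge4N$, then $L_u\ge\omega_Nk/(8\sqrt N)$.
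\end{lemma}

\begin{proof}
We may assume that $u\not\equiv0$. Set
\[
H(r)=\int_{\partial B_r}u^2,\qquad D(r)=\int_{B_r}\big(|\nabla u|^2-u^2+u^4\big)=\int_{\partial B_r}uu_\rho,\qquad F=\frac{rD}{H}.
\]
By analyticity, $H>0$ for small $r$ and $F(0^+)\ge k$. We have $H'=(N-1)H/r+2D$, and \eqref{Poh} gives
\[
D'=\int_{\partial B_r}\Big(2u_\rho^2+\frac{u^4}{2}\Big)+\frac{N-2}{r}D-\frac1r\int_{B_r}\Big(2u^2+\frac{N-4}{2}u^4\Big).
\]
Using $u^4\le u^2$ and $D^2\le H\int_{\partial B_r}u_\rho^2$, we find
\[
F'\ge-\frac NH\int_{B_r}u^2 .
\]
Suppose that $F\ge k/2$ on $(0,r)$. Then $s^{1-N-k}H(s)$ is non-decreasing there. So $H(r)>0$ and $\int_{B_r}u^2\le rH(r)/k$. Consequently $F'(s)\ge-Ns/k$ on $(0,r)$, and
\[
F(r)\ge k-\frac{Nr^2}{2k}.
\]
By continuity, $F\ge k/2$ up to $r=k/\sqrt N$. At this radius, $|u|\le1$ gives
\[
\int_{B_r}u^2\le \frac Nk|B_r|\le\frac14|B_r| .
\]
Since $W\ge\frac14-\frac{u^2}{2}$, we obtain $L_u\ge\phi_u(r)\ge\omega_Nr/8$.
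\end{proof}

\begin{proof}[Proof of Theorem \ref{T:genus}]
\emph{Upper bound.} Let $J_k(u)$ be the list of the derivatives $\partial^\alpha u(0)$ with $|\alpha|<k$ and $\alpha_N\le1$. It has at most $2k^{N-1}$ entries, and it is odd and continuous on $\cS_L$.

If $J_k(u)=0$, then $u$ vanishes to order at least $k$. Indeed, the first non-zero term of the Taylor series of $u$ is a harmonic polynomial, and its Cauchy data on $\{x_N=0\}$ cannot vanish. By Lemma \ref{L:freq}, $J_k$ has no zero on $\cS_L$ once $k\ge4N$ and $k>8\sqrt NL/\omega_N$. This proves the upper bound.

\smallskip
\emph{Lower bound.} Let $Y$ range over the unit sphere of the space of homogeneous polynomials of degree $d$. This space has dimension
\[
D=\binom{d+N-1}{N-1}\ge\frac{(d+1)^{N-1}}{(N-1)!}.
\]
Let $\sigma_Y=\mathrm{sign}\,Y$. On almost every line parallel to an axis, $Y$ changes sign at most $d$ times. So the total variation $\mu_Y=|\nabla\sigma_Y|$ satisfies $\mu_Y(B_1)\le Cd$. By homogeneity,
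\[
\mu_Y(B_{R+1}\setminus B_{R-1})\le Cd\,R^{N-2}\qquad\text{for }R\ge2 .
\]
Fix a smooth mollifier $\eta\ge0$ supported in $B_1$, and let $g_Y=\eta*\sigma_Y$. The map $Y\mapsto\sigma_Y$ is continuous in $L^1_{loc}$. Hence $(g_Y)$ restricts to a continuous odd family on $\partial B_R$.

Both $|\nabla g_Y(x)|$ and $1-|g_Y(x)|$ are at most $C\min\{1,\mu_Y(x+B_1)\}$. For the second quantity this follows from the Poincar\'e inequality in $BV$. Therefore
\[
\tfrac12|\nabla g_Y(x)|^2+W(g_Y(x))\le C\mu_Y(x+B_1).
\]
Fubini's theorem now gives $\cB_R(g_Y)\le C_0d$, with $C_0=C_0(N)$, for all $Y$ and all $R\ge2$.

Take $d=\lfloor L/C_0\rfloor$. Suppose that $\Lambda:\cS_L\to\R^k\setminus\{0\}$ is odd and continuous, with $k<D$. By analyticity and compactness, restriction embeds $\cS_L$ in $C(\overline{B_1})$. By Tietze's theorem, $\Lambda$ has a bounded continuous extension to that space, and we replace the extension by its odd part.

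Item iii) of Proposition \ref{P:top} gives, for each $R\ge2$, a solution $u_R$ with datum some $g_Y$ and with $\Lambda(u_R)=0$. By Theorem \ref{T:transfer}, a subsequence converges to some $u\in\cS_L$. Then $\Lambda(u)=0$, a contradiction. Hence $\gamma(\cS_L)\ge D\ge cL^{N-1}$.

\smallskip
Finally, the lower bound shows that $J_k$ has a zero in $\cS_{Ck}$. The opposite estimate on the least energy is Lemma \ref{L:freq} for $k\ge4N$, and it follows from $L_u\ge\lm$ for $k<4N$.
\end{proof}

\section{The second energy level in every dimension}\label{sec:second}

For $p,q\ge2$ with $p+q=N$, let
\[
\cC_{p,q}=\{(x,y)\in\R^p\times\R^q\ :\ (q-1)|x|^2=(p-1)|y|^2\}
\]
be the minimal quadratic cone. We set
\[
\theta_2=\theta_3=2,\qquad\theta_N=\Theta\big(\cC_{\lfloor N/2\rfloor,\lceil N/2\rceil}\big)\quad\text{for }N\ge4 .
\]
By Appendix \ref{app:cones}, $\theta_N$ is the least density of these cones in $\R^N$, and $\theta_N<\theta_{N-1}$ for $N\ge4$.

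Farina proved in \cite[Section 5]{Far} that $\ell_2=\theta_N\lm$ for $N\le4$, using the theorem of Marques and Neves \cite{MN} when $N=4$. For $N\ge5$ he obtained an upper bound from the saddle solutions of Cabr\'e and Terra \cite{CT}. Let $\ell_2(\mathcal M)$ denote the second level in the class $\mathcal M$ of non-constant local minimizers. The next result answers his Questions 11 and 1.

\begin{theorem}{\bf (Value of the second energy level)}\label{T:second}
Assume $N\ge4$.
\begin{itemize}
\item[i)] $\ell_2=\theta_N\lm$, and this level is attained.
\item[ii)] For every $\theta<\theta_{N-1}$ there are finitely many energy levels in $[0,\theta\lm]$. In particular, $\ell_2$ is isolated.
\item[iii)] If $N\ge8$, then $\ell_2(\mathcal M)=\theta_N\lm$, and this level is attained in $\mathcal M$.
\end{itemize}
\end{theorem}

The lower bound uses the following geometric result.

\begin{theorem}{\bf (The Solomon-Yau inequality \cite{MN,OAI-SY})}\label{T:SY}
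Assume $N\ge4$. A closed connected minimal hypersurface of $\Sp^{N-1}$ which is not totally geodesic has area at least that of the smallest minimal Clifford product, that is, at least $\theta_N|\Sp^{N-2}|$.
\end{theorem}

\begin{remark}
For $N\ge5$, Theorem \ref{T:SY} is the main result of the preprint \cite{OAI-SY}. We use that preprint only through Lemma \ref{L:red}. In particular, the bound $\ell_2\le\theta_N\lm$, item ii) for $N=4,5$, and hence the attainment of $\ell_2$ in $\R^5$, do not depend on it. Neither do the theorems of the other sections.
\end{remark}

\begin{remark}
In even dimensions the saddle solution lies on the second level, as suggested in \cite{Far}. In odd dimensions the upper bound of \cite{Far} is not sharp. The candidate proposed there for $\ell_2(\mathcal M)$ in $\R^9$, the solution of del Pino, Kowalczyk and Wei, has energy $\theta_8\lm>\theta_9\lm$.
\end{remark}

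The upper bound comes from Section \ref{sec:ex}. Solutions asymptotic to $\cC_{p,q}$ were built in \cite{CT} for $p=q$, and in \cite{PW,LWW} for minimizing cones. In $\R^5$ and $\R^7$ the relevant cone is unstable and no reflection exchanges its two sides. The argument below treats all the cases at once.

\begin{theorem}{\bf (Realization of the quadratic cones)}\label{T:quad}
Let $p,q\ge2$ and $a\in(-1,1)$. There is an $O(p)\times O(q)$-invariant solution of \eqref{AC} in $\R^{p+q}$ with $u(0)=a$ and $L_u=\Theta(\cC_{p,q})\lm$. Its only limit cone is $\cC_{p,q}$, with multiplicity one.
\end{theorem}

\begin{proof}
Let $\varphi=\arctan(|y|/|x|)\in[0,\pi/2]$. For $0<\varphi<\pi/2$, the corresponding orbit in $\Sp^{N-1}$ has area
\[
A(\varphi)=|\Sp^{p-1}|\,|\Sp^{q-1}|\cos^{p-1}\varphi\,\sin^{q-1}\varphi .
\]
An orbit is minimal exactly when $A'(\varphi)=0$. This happens only at the maximum point of $A$, which gives the link of $\cC_{p,q}$.

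For large $R$, choose a smooth function $\psi$ on $[0,\pi R/2]$ with $0\le\psi'\le1$. We require that $\psi$ is constant near each endpoint and that $\psi'=1$ on $[2,\pi R/2-2]$. The functions
\[
g_\tau=h\big(\psi(R\varphi)+\tau\big),\qquad\tau\in[-\infty,+\infty],
\]
form a continuous path of smooth invariant data on $\partial B_R$ from $-1$ to $1$. We have $A(\varphi)\le C/R$ wherever $\psi'(R\varphi)\ne1$. So the coarea formula gives
\[
\cB_R(g_\tau)\le\frac{\cs\max A}{N-1}+\frac CR=\Theta(\cC_{p,q})\lm+\frac CR .
\]
The proof of item ii) of Proposition \ref{P:top} applies without change in the subspace of invariant functions. Together with Theorem \ref{T:transfer}, it gives an invariant entire solution with $u(0)=a$ and $L_u\le\Theta(\cC_{p,q})\lm$. This solution is not constant, since $|a|<1$ and $L_u<\infty$.

Let $V$ be a limit cone of $u$. Its support is an invariant cone of locally finite $\mathcal H^{N-1}$-measure. So the values $\varphi\in(0,\pi/2)$ that occur in it are isolated. By the constancy theorem and stationarity, each of them gives a minimal orbit. The subspaces $\{x=0\}$ and $\{y=0\}$ have codimension at least two and carry no mass. Hence $V$ is a positive integer multiple of $\cC_{p,q}$, and the energy bound forces this integer to be $1$.
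\end{proof}

To use Theorem \ref{T:SY} we must exclude singular links. We do this by the dimension reduction that \cite[Theorem 5.4]{Far} carries out for $N\le4$.

Let $\cV_N$ be the set of non-zero stationary integral $(N-1)$-dimensional cones in $\R^N$ whose associated flat chain mod $2$ has no boundary. By item iii) of Theorem \ref{T:cone}, it contains all limit cones. By \cite{All,Wh}, stationarity, integrality and the absence of boundary mod $2$ are together preserved under varifold convergence.

\begin{lemma}\label{L:red}
Let $V\in\cV_N$.
\begin{itemize}
\item[i)] If $N\ge3$ and $\Theta(V)<\theta_{N-1}$, then $V$ is the multiplicity one cone over a smooth, closed, connected, embedded minimal hypersurface of $\Sp^{N-1}$.
\item[ii)] If $N\ge2$ and $\Theta(V)<\theta_N$, then $V$ is a hyperplane of multiplicity one.
\end{itemize}
\end{lemma}

\begin{proof}
A member of $\cV_2$ consists of an even number of rays, counted with multiplicity. This and stationarity give ii) for $N=2$.

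Assume ii) in dimension $N-1$, and let $\Theta(V)<\theta_{N-1}$. A tangent cone at a point $x\ne0$ of the support splits as $V'\times\R$, with $V'\in\cV_{N-1}$ and $\Theta(V')\le\Theta(V)$. So $V'$ is a hyperplane of multiplicity one, and $x$ is a regular point by Allard's theorem \cite{All}. The link is connected by Frankel's theorem. This is i) in dimension $N$.

Since $\theta_N\le\theta_{N-1}$, item ii) in dimension $N$ now follows from Theorem \ref{T:SY} if $N\ge4$. If $N=3$, the link is a great circle.
\end{proof}

We also recall the \L ojasiewicz-Simon inequality \cite[Theorem 3]{Sim}. Let $\Sigma\subset\Sp^{N-1}$ be a smooth closed embedded minimal hypersurface. There are $\beta\in(0,1]$ and $C_\Sigma$ such that every normal graph $\Sigma'$ over $\Sigma$ with small $C^3$ norm satisfies
\begin{equation}\label{Loj}
\big|\,|\Sigma'|-|\Sigma|\,\big|\le C_\Sigma\,\|H_{\Sigma'}\|_{L^2}^{1+\beta},
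\end{equation}
where $H_{\Sigma'}$ is the mean curvature.

\begin{proof}[Proof of Theorem \ref{T:second}]
Item i) follows from item iv) of Theorem \ref{T:cone}, item ii) of Lemma \ref{L:red} and Theorem \ref{T:quad}.

For ii), suppose that $V_j\in\cV_N$ have pairwise distinct densities, all at most $\theta$. A subsequence converges to some $V\in\cV_N$ with $\Theta(V)\le\theta$. By Lemma \ref{L:red}, $V$ has a smooth link of multiplicity one. By Allard's theorem the links of the $V_j$ converge smoothly to it. Then \eqref{Loj} gives $\Theta(V_j)=\Theta(V)$ for large $j$, a contradiction.

For iii), recall that $\cC_{\lfloor N/2\rfloor,\lceil N/2\rceil}$ is strictly area-minimizing when $N\ge8$. For every strictly minimizing quadratic cone, Liu, Wang and Wei \cite{LWW} constructed a local minimizer whose zero set is asymptotic to it. By \cite[Theorem 2.1]{Far}, limit cones of local minimizers have multiplicity one. So this minimizer has energy $\theta_N\lm$. On the other hand, $\ell_2(\mathcal M)\ge\ell_2$.
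\end{proof}

\section{The energy levels in dimension four : an accumulation phenomenon}\label{sec:four}

In the plane the positive energy levels are the integer multiples of $\lm$ \cite[Theorem 4.1]{Far}. For $N\ge4$, Farina showed that non-integer multiples occur. In fact, even discreteness is lost.

\begin{theorem}{\bf (Accumulation of energy levels)}\label{T:four}
In $\R^4$ the positive energy levels below $2\lm$ form an infinite increasing sequence
\[
\lm<\frac\pi2\,\lm<\ell_3<\ell_4<\cdots,
\]
which converges to $2\lm$. For every $N\ge4$, the level $2\lm$ is an accumulation point of energy levels.
\end{theorem}

We first record what Section \ref{sec:ex} gives for a symmetric hypersurface.

\begin{proposition}\label{P:sym}
Let $\Sigma\subset\Sp^{N-1}$, $N\ge3$, be a smooth closed connected embedded hypersurface. Let $G\subset O(N)$ be its symmetry group. Set $\chi(\gamma)=-1$ if $\gamma$ exchanges the two sides of $\Sigma$, and $\chi(\gamma)=1$ otherwise. Then there is an entire solution with $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in G$, and
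\[
L_u\le\frac{|\Sigma|}{|\Sp^{N-2}|}\,\lm .
\]
\end{proposition}

\begin{proof}
Let $d$ be the signed distance to $\Sigma$ in the sphere. It is smooth on $\{|d|<2\delta\}$ for some $\delta>0$. Let $\kappa$ be smooth, odd and non-decreasing, with $\kappa(s)=s$ near $0$ and $\kappa$ constant on $[\delta,\infty)$. The data
\[
g_R(x)=h\big(R\,\kappa(d(x/R))\big)
\]
are smooth and equivariant. By the coarea formula, $\cB_R(g_R)\to\cs|\Sigma|/(N-1)$. We conclude by item i) of Proposition \ref{P:top} and Theorem \ref{T:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:four}]
Write $\R^4=\mathbb C\times\mathbb C$. For $g\ge1$, Lawson's minimal surface $\xi_{1,g}\subset\Sp^3$ is closed, connected and embedded \cite{Law}. Its area is less than $8\pi$ \cite{Kus}. It contains the unit circles of the real planes
\[
\Pi_{j,k}=\mathrm{span}_\R\big\{(\exp(i\pi j/(g+1)),0),\ (0,i^k)\big\},\qquad j\in\mathbb Z,\quad k=0,1 .
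\]
The rotation of angle $\pi$ about each $\Pi_{j,k}$ preserves the surface and exchanges its sides.

Proposition \ref{P:sym} thus gives a solution $u_g$ which vanishes on all the $\Pi_{j,k}$ and has $L_{u_g}<2\lm$. It is not constant. By item i) of Theorem \ref{T:cone}, the support of any limit cone $V_g$ of $u_g$ contains these planes.

Let $V$ be a subsequential limit of the $V_g$ as $g\to\infty$. By the monotonicity formula, its support contains every limit of points of the supports of the $V_g$. Hence it contains the two hyperplanes $\mathbb C\times\R$ and $\mathbb C\times i\R$, so that $\Theta(V)\ge2$. It follows that $L_{u_g}\to2\lm$ from below.

There are therefore infinitely many levels below $2\lm$. By item ii) of Theorem \ref{T:second} they accumulate nowhere else. For $N>4$ we add redundant variables, which does not change the ratio $L_u/\lm$ \cite[Proposition 8.4]{Far}.
\end{proof}

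\section{Finite energy solutions in the plane : no Pythagorean interface}\label{sec:plane}

In $\R^2$ a limit cone is a balanced finite union of rays with integer multiplicities. Farina observed that each Pythagorean triple $(a,b,c)$ gives an admissible junction of three rays, with multiplicities $c$, $c$ and $2b$. His Question 10 asks whether such a junction can occur.

K. Wang \cite{Wa2} proved that the limit cone is unique, and that it has multiplicity one if the Morse index is finite. We show that no assumption on the index is needed. The convex potential used below appears in \cite{Smy,Wa2}.

\begin{theorem}{\bf (Multiplicity one in the plane)}\label{T:plane}
Let $u$ solve \eqref{AC} in $\R^2$ with $L_u=m\lm$, $1\le m<\infty$. Then its limit cone consists of $2m$ distinct rays $\{tv_j:t>0\}$, $|v_j|=1$, each of multiplicity one. For each $j$ there are a sign and a number $b_j$ such that
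\[
u(x+tv_j)\longrightarrow\pm h(x\cdot v_j^\perp-b_j)\qquad\text{in }C^2_{loc}(\R^2),\quad\text{as }t\to+\infty .
\]
In particular, no solution has a Pythagorean limit interface.
\end{theorem}

\begin{proof}
By the equation, the rows of the symmetric matrix $PI+\nabla u\otimes\nabla u$ are curl free. So there is a function $U$ with
\[
D^2U=PI+\nabla u\otimes\nabla u,\qquad U(0)=0,\qquad\nabla U(0)=0 .
\]
Since $P\ge0$, $U$ is convex and non-negative. Moreover $\Delta U=2W(u)$, so the mean of $U$ on $\partial B_r$ is at most $L_ur/\pi$. Hence $U$ has linear growth, and being convex it is Lipschitz.

As $R\to\infty$, $U(Rx)/R$ increases to a convex, positively $1$-homogeneous function $U_\infty$. By item ii) of Theorem \ref{T:cone}, $\Delta U_\infty=\cs\|V\|$ for every limit cone $V$. So $V$ is unique, and $U_\infty$ is linear on each sector between consecutive rays.

Fix a ray of multiplicity $k$, and rotate so that its direction is $e_1$. The gradients $p_\pm$ of $U_\infty$ on the sectors just above and just below it satisfy
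\[
p_+-p_-=k\cs\,e_2,\qquad p_\pm\cdot e_1=U_\infty(e_1)=:b .
\]
Let $\xi_\pm$ be unit vectors interior to these sectors. By item i) of Theorem \ref{T:cone}, the distance from $t\xi_\pm$ to $\{u=0\}$ grows linearly in $t$. Since $|D^2U|\le2W(u)$, estimate \eqref{decay} shows that $D^2U(t\xi_\pm)$ decays exponentially.

Consider the tangent plane to $U$ at $t\xi_\pm$. Its slope tends to $p_\pm$. Its value at the origin has derivative $-t\,\xi_\pm\cdot D^2U(t\xi_\pm)\xi_\pm$ with respect to $t$, so it tends to a finite limit $a_\pm$. By convexity,
\begin{equation}\label{supp}
U(x)\ge p_\pm\cdot x+a_\pm\qquad\text{for all }x\in\R^2 .
\end{equation}

For each $x$, the function $t\mapsto U(x+te_1)-bt$ is convex and is $o(t)$ at $+\infty$. So it is non-increasing. By \eqref{supp} it is bounded below. Its limit has the form $bx_1+\psi(x_2)$, with $\psi$ convex and $\psi(x_2)\ge(p_\pm\cdot e_2)x_2+a_\pm$. Hence
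\begin{equation}\label{mass}
\int_\R\psi''\ge k\cs .
\end{equation}

Let $\bar u$ be any limit of $u(\cdot+te_1)$ along a sequence $t\to+\infty$, and let $\bar P\ge0$ be the corresponding function $P$. Passing to the limit in the formula for $D^2U$, we find
\[
\bar P+(\partial_1\bar u)^2=0,\qquad 2W(\bar u)=\psi''.
\]
Thus $\bar u$ depends only on $x_2$ and $\bar P=0$. So $\bar u$ is $\pm1$ or a translate of $\pm h$, and $\int_\R 2W(\bar u)\,dx_2$ equals $0$ or $\cs$ accordingly. Comparing with \eqref{mass}, we get $k=1$ and $\bar u=\pm h(x_2-b_j)$, where $b_j$ is determined by $\psi$. The set of the limits $\bar u$ is connected, so the sign is determined as well.

Finally, each ray contributes $\cs=\lm/2$ to the energy, so there are $2m$ rays.
\end{proof}

\section{Uniqueness of the limit cone}\label{sec:uniq}

In Theorem \ref{T:cone} the cone may a priori depend on the sequence $R_j$. We prove the analogue of L. Simon's uniqueness theorem \cite{Sim}, following his scheme. For a related result on minimizers asymptotic to the Simons cone see \cite{LSa}.

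\begin{theorem}{\bf (Uniqueness of smooth limit cones)}\label{T:uniq}
Assume $N\ge3$, and let $u$ be a solution of \eqref{AC} with finite energy. Suppose that one limit cone of $u$ is the multiplicity one cone $\cC$ over a smooth closed embedded hypersurface $\Sigma\subset\Sp^{N-1}$. Then $\cC$ is the only limit cone of $u$.
\end{theorem}

\begin{corollary}
The limit cone is unique for every non-constant local minimizer in $\R^8$. It is also unique for every solution in $\R^N$, $N\ge3$, with $0<L_u<\theta_{N-1}\lm$.
\end{corollary}

\begin{proof}
In the first case, limit cones are area-minimizing boundaries \cite[Theorem 2.1]{Far}, and in $\R^8$ these are smooth away from the vertex. In the second case use Lemma \ref{L:red}.
\end{proof}

We shall use the Allard-type theorem of K. Wang \cite[Theorem 9.1]{Wa1}. It provides constants $\tau,\alpha\in(0,1)$ and $K$, depending only on $N$, with the following property. If $u$ is an entire solution, $u(0)=0$, $r\ge K$ and $\phi_u(Kr)\le(1+\tau)\lm$, then, after a rotation, the zero set of $u(r\,\cdot)$ in the unit cylinder is the graph of a function with $C^{1,\alpha}$ norm at most $K$.

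\begin{lemma}\label{L:prof}
Let $u$ be an entire solution and let $\varrho$ be large. Suppose that, in $B_\varrho$, $u>0$ where $x_N>1/\varrho$ and $u<0$ where $x_N<-1/\varrho$. Then
\[
\|u-h(x_N)\|_{C^1(B_{\varrho^{1/4}})}\le C\varrho^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $|x|\le\varrho^{1/4}+1$. Modica's estimate says that $h^{-1}(u)$ is $1$-Lipschitz. So $|u(x)|\le h(|x_N|+1/\varrho)$.

Suppose now that $x_N>2/\varrho$. Let $r=\varrho/4$, and consider the ball of center $z=(x',2/\varrho+r)$ and radius $r$. On its closure $u>0$. In the shell $r-\sqrt r<|y-z|<r$, let $d$ be the positive radial harmonic function which vanishes on the outer sphere and has $|\nabla d|=1$ on the inner one. Then
\[
1-Cr^{-1/2}\le|\nabla d|\le1 .
\]
For $0\le\lambda\le1-1/r$, the function $\lambda h(d)$ is a subsolution. By \eqref{decay} it lies strictly below $u$ on the boundary of the shell. Increasing $\lambda$ from $0$ and using the strong maximum principle, we get $u\ge(1-1/r)h(d)$ in the shell. Hence $u(x)\ge h(x_N)-C\varrho^{-1/2}$.

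The case $x_N<-2/\varrho$ is symmetric, and this proves the $C^0$ estimate on $B_{\varrho^{1/4}+1}$. The gradient estimate follows, since $u-h(x_N)$ solves a linear equation with bounded potential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uniq}]
In this proof constants may depend on $\Sigma$. Let $E$ be the set associated with $\cC$ by Theorem \ref{T:cone}, and let $A=\{\frac12<|x|<2\}$. Set $G(t)=\frac{2}{\cs}\int_0^t\sqrt{2W}$ and
\[
\mathcal D(r)=\big\|G(u(r\,\cdot))-({\bf 1}_E-{\bf 1}_{\R^N\setminus E})\big\|_{L^1(A)},\qquad
\delta(r)^2=\phi_u(4r)-\phi_u(r/2).
\]
By assumption, $\liminf_{r\to\infty}\mathcal D(r)=0$. Differentiating $G(u(rx))$ in $r$, and using the Cauchy-Schwarz inequality and \eqref{mon}, we get
\begin{equation}\label{move}
|\mathcal D(r')-\mathcal D(r)|\le Cr^{1-N}\int_{B_{4r}\setminus B_{r/2}}\sqrt{2W}\,|u_\rho|\le C\delta(r)\qquad\text{for }r\le r'\le2r .
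\end{equation}

\emph{Step 1. The zero set is a graph.} Suppose that $r_j\to\infty$ and $\mathcal D(r_j)\to0$. Let $(V',E')$ be a limit pair along a subsequence. Both $E$ and $E'$ are cones and they agree in $A$, so $E'=E$. Then $\|V'\|\ge\|\cC\|$ by item iii) of Theorem \ref{T:cone}. The two densities are equal, so $V'=\cC$.

It is therefore enough to prove that $\mathcal D(r)\to0$. Near $\cC$ we use the coordinates
\[
(t,\omega,s)\longmapsto \exp(t)\big(\cos s\ \omega+\sin s\ \nu_\Sigma(\omega)\big),\qquad\omega\in\Sigma .
\]
Along a sequence $r_j$ as above, the zeros of $u(r_j\cdot)$ converge to $\cC$. Wang's theorem applies on small balls around those in a neighbourhood of $\overline A$. After decreasing $\alpha$, interpolation gives the following statement.

If $r\ge\bar r$ and $\mathcal D(r)\le\bar\eta$, then $\Gamma=\{u(r\,\cdot)=0\}$ is, in a neighbourhood of $\overline A$, a graph $s=f(t,\omega)$ across which $u(r\,\cdot)$ changes sign. The norm $\|f\|_{C^{1,\alpha}}$ is as small as we wish if $\bar r$ is large and $\bar\eta$ is small. In Steps 2 and 3 we fix such an $r$.

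\smallskip
\emph{Step 2. The zero set is almost minimal.} Let $z\in\Gamma\cap\overline A$ and $\varrho=r^{\alpha/4}$. In the ball of center $rz$ and radius $\varrho$, the zero set of $u$ is within $\varrho^{1+\alpha}r^{-\alpha}\le1/\varrho$ of its tangent plane. So Lemma \ref{L:prof} applies at $rz$.

We integrate along each $s$-line. We use the lemma where $r|s-f|\le c\varrho^{1/4}$, and we use \eqref{decay} with $e\le 2W$ elsewhere. Let $\nu$ be the normal to $\Gamma$ and let $\varepsilon=\varrho^{-1/4}$. We obtain
\begin{equation}\label{approx}
\begin{split}
r\int_AF(x)\,e(rx)\,dx&=\cs\int_{\Gamma\cap A}F+O(\varepsilon),\\
r\int_AF(x)\,(\nabla u\otimes\nabla u)(rx)\,dx&=\cs\int_{\Gamma\cap A}F\,\nu\otimes\nu+O(\varepsilon).
\end{split}
\end{equation}
This holds uniformly over measurable $F$ with $|F|\le 1$ which are $1$-Lipschitz in $s$ near $\cC$.

Let $Z=(-t_0,t_0)\times\Sigma$, and let $\mathcal A(f)$ be the area of the graph of $f$ over $Z$. Let $\xi$ be Lipschitz on $Z$ and zero on $\partial Z$. We test the divergence free tensor $eI-\nabla u\otimes\nabla u$ with the field $\xi\,\partial_s$, cut off in $s$ away from $\Gamma$. By \eqref{approx},
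\begin{equation}\label{almost}
|d\mathcal A(f)\,\xi|\le C\varepsilon\|\xi\|_{C^{0,1}}.
\end{equation}
Since $|\partial_tf|\le C|x\cdot\nu|$, formulas \eqref{approx} and \eqref{mon} also give
\begin{equation}\label{radial}
\|\partial_tf\|_{L^2(Z)}^2\le C\big(\delta(r)^2+\varepsilon\big).
\end{equation}

\emph{Step 3. A \L ojasiewicz inequality for $\phi_u$.} Fix $t_0$ so small that the second variation of $\mathcal A$ is uniformly coercive on $H^1_0(Z)$ at every function of small $C^1$ norm. By the implicit function theorem in $C^{1,\alpha}$, there is a small $\tilde f$ with $\tilde f=f$ on $\partial Z$ whose graph $\tilde\Gamma$ is minimal. Taking $\xi=f-\tilde f$ in \eqref{almost} and using coercivity, we get
\[
\|f-\tilde f\|_{H^1(Z)}^2\le C\varepsilon .
\]
Set $\kappa=\delta(r)+\sqrt\varepsilon$. By \eqref{radial}, $\|\partial_t\tilde f\|_{L^2(Z)}\le C\kappa$.

The equation for $\tilde f$ is autonomous in $t$, so $\partial_t\tilde f$ solves its linearization. Interior estimates give $\|\partial_t\tilde f\|_{C^2}\le C\kappa$ for $|t|\le t_0/2$. For these $t$, the equation shows that the graph of $\tilde f(t,\cdot)$ has mean curvature $O(\kappa)$ in the sphere. By \eqref{Loj} its area is $|\Sigma|+O(\kappa^{1+\beta})$.

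Let $\psi=\psi(|x|)\ge0$ be a fixed non-zero smooth function supported in $\{|t|<t_0/2\}$. The area element is even in $\partial_t\tilde f$. Therefore
\[
\int_\Gamma\psi=\int_{\tilde\Gamma}\psi+O(\sqrt\varepsilon)=\int_\cC\psi+O\big(\kappa^{1+\beta}+\sqrt\varepsilon\big).
\]
Put $I=\int\psi(\rho)\,d(\rho^{N-1})$. Then $\cs\int_\cC\psi=L_uI$, while
\[
r\int\psi\,e(rx)\,dx=\int\psi(\rho)\,d\big(\rho^{N-1}\phi_u(r\rho)\big)=\phi_u(r)\,I+O\big(\delta(r)^2\big).
\]
Comparing the two by \eqref{approx}, and writing $\sqrt\varepsilon=r^{-\sigma}$ with $\sigma>0$, we conclude that
\begin{equation}\label{LojAC}
L_u-\phi_u(r)\le C\big(\delta(r)^{1+\beta}+r^{-\sigma}\big).
\end{equation}

\emph{Step 4. Summation.} For $r_0\ge\bar r$ set
\[
r_j=2^jr_0,\qquad a_j=L_u-\phi_u(r_j)+r_j^{-\sigma},\qquad b_j^2=a_{j-1}-a_{j+2}.
\]
Then $b_j^2\ge\delta(r_j)^2+c\,r_j^{-\sigma}$. As long as $\mathcal D(r_j)\le\bar\eta$, inequality \eqref{LojAC} gives
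\[
a_{j-1}\le a_j+b_j^2\le Cb_j^{1+\beta}.
\]
With $\lambda=\beta/(1+\beta)$ it follows that
\[
a_{j-1}^\lambda-a_{j+2}^\lambda\ge\lambda\,a_{j-1}^{\lambda-1}b_j^2\ge c\,b_j\ge c\,\delta(r_j).
\]
We sum these inequalities and use \eqref{move}. If $\mathcal D(r_j)\le\bar\eta$ for $0\le j\le J$, then
\[
\mathcal D(r)\le\mathcal D(r_0)+Ca_{-1}^\lambda\qquad\text{for }r_0\le r\le r_{J+1}.
\]
The right-hand side can be made arbitrarily small by the choice of $r_0$. Once it is less than $\bar\eta$, the estimate holds for every $J$ by induction. Hence $\mathcal D(r)\to0$.
\end{proof}

\appendix

\section{The densities of the quadratic cones}\label{app:cones}

\begin{proposition}
Assume $N\ge4$. The minimum of $\Theta(\cC_{p,q})$ over $p+q=N$, $p,q\ge2$, is $\theta_N$. Moreover $\theta_N<\theta_{N-1}$, and $\theta_N\to\sqrt2$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Let $k=p-1$ and $l=q-1$. The link of $\cC_{p,q}$ is a product of spheres of dimensions $k$ and $l$, with radii $\sqrt{k/(k+l)}$ and $\sqrt{l/(k+l)}$. Hence
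\[
\Theta(\cC_{p,q})=\frac{\lambda_k\lambda_l}{\lambda_{k+l}},\qquad\lambda_k=|\Sp^k|\Big(\frac{k}{2\pi}\Big)^{k/2}\exp\Big(-\frac k2\Big).
\]
The $\lambda_k$ are the Gaussian densities of spheres computed by Stone \cite{St}. We have $\lambda_k=\sqrt2\exp\mu(k/2)$, where
\[
\mu(x)=x\log x-x+\tfrac12\log2\pi-\log\Gamma(x+\tfrac12).
\]
By Stirling's formula, $\mu(x)\to0$ as $x\to\infty$. Also
\[
\mu''(x)=\frac1x-\sum_{j\ge0}\frac1{(x+j+\frac12)^2}>\frac1x-\sum_{j\ge0}\frac{1}{(x+j)(x+j+1)}=0 .
\]
By strict convexity, $\mu(\frac k2)+\mu(\frac l2)-\mu(\frac{k+l}2)$ is strictly decreasing in each of $k$ and $l$. For fixed $k+l$ it is least when $|k-l|\le1$. Since $\theta_4=\pi/2<2$, all the claims follow.
\end{proof}

The first values are
\[
\theta_4=\frac\pi2,\quad\theta_5=\frac{8}{3\sqrt3},\quad\theta_6=\frac32,\quad\theta_7=\frac{48\sqrt{15}}{125},\quad\theta_8=\frac{15\pi}{32},\quad\theta_9=\frac{768\sqrt{21}}{2401}.
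\]

\section{Open questions}

\begin{Oquestion}
\emph{Do local minimizers have finitely many energy levels when $N\ge9$?}

This is Question 4 of \cite{Far}. Theorem \ref{T:second} gives finiteness only below $\theta\lm$, for each $\theta<\theta_{N-1}$. Theorem \ref{T:four} shows that an upper bound on the energy is not enough by itself.
\end{Oquestion}

\begin{Oquestion}
\emph{Is every minimal cone with a smooth embedded link the limit cone of an entire solution?}
\end{Oquestion}

\begin{Oquestion}
\emph{Does $\gamma(\cS_L)/L^{N-1}$ have a limit as $L\to\infty$?}
\end{Oquestion}

\begin{Oquestion}
\emph{Is every energy level in $\R^3$ an integer multiple of $\lm$?}
\end{Oquestion}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{CT} X. Cabr\'e, J. Terra, \emph{Saddle-shaped solutions of bistable diffusion equations in all of $\R^{2m}$}, J. Eur. Math. Soc. 11 (2009).

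\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen-Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Weyl type bounds for harmonic functions}, Invent. Math. 131 (1998).

\bibitem{Dei} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{Far} A. Farina, \emph{On the classification of entire solutions to the Allen-Cahn equation in any dimension}, arXiv:2611.01024.

\bibitem{Far11} A. Farina, \emph{The Eleven Questions : March 2016 - October 2026}, arXiv:2611.01088.

\bibitem{GG} P. Gaspar, M. A. M. Guaraco, \emph{The Allen-Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

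\bibitem{HT} J. E. Hutchinson, Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{Ilm} T. Ilmanen, \emph{Convergence of the Allen-Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993).

\bibitem{KLP} M. Kowalczyk, Y. Liu, F. Pacard, \emph{The space of 4-ended solutions to the Allen-Cahn equation in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem{Kus} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989).

\bibitem{Law} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem{LSa} S. Lee, L. Sarnataro, \emph{A uniqueness theorem for Allen-Cahn global minimizers asymptotic to the Simons cone}, arXiv:2611.13435.

\bibitem{LS} J. Leray, J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934).

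\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen-Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem{LWW} Y. Liu, K. Wang, J. Wei, \emph{Global minimizers of the Allen-Cahn equation in dimension $n\ge8$}, J. Math. Pures Appl. 108 (2017).

\bibitem{MN} F. C. Marques, A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).

\bibitem{Mod} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{OAI-DG} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI-SY} OpenAI, \emph{The Solomon-Yau least-volume theorem}, preprint, September 2026, github.com/openai/math.

\bibitem{PW} F. Pacard, J. Wei, \emph{Stable solutions of the Allen-Cahn equation in dimension 8 and minimal cones}, J. Funct. Anal. 264 (2013).

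\bibitem{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{Smy} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem{St} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem{Wa1} K. Wang, \emph{A new proof of Savin's theorem on Allen-Cahn equations}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Wa2} K. Wang, \emph{Some remarks on the structure of finite Morse index solutions to the Allen-Cahn equation in $\R^2$}, NoDEA Nonlinear Differential Equations Appl. 24 (2017).

\bibitem{Wh} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).

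\end{thebibliography}

\end{document}
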